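\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\def\R{{\mathbb R}}
\def\calM{{\mathcal M}}
\def\calB{{\mathcal B}}
\def\calA{{\mathcal A}}
\def\calE{{\mathcal E}}
\def\calF{{\mathcal F}}
\def\calK{{\mathcal K}}
\def\calN{{\mathcal N}}
\def\calO{{\mathcal O}}
\def\calZ{{\mathcal Z}}
\def\del{\partial}
\def\eps{\varepsilon}
\def\les{\lesssim}
\def\lesE{\lessapprox}
\def\la{\langle}
\def\ra{\rangle}
\def\uL{\underline{L}}
\def\osc{\operatorname{osc}}
\def\dv{\operatorname{div}}
\def\Hess{\operatorname{Hess}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title[Wave maps without bounded geometry]{Critical wave maps into nonpositively curved targets without bounded geometry}
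\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global regularity and scattering for wave maps of arbitrary energy from $\R^{2+1}$ into any complete manifold whose sectional curvature is nonpositive and grows at most like a small fixed power of the distance. No symmetry is assumed, and nothing is assumed about derivatives of the curvature. The main step is an a priori bound on the diameter of the image which is polynomial in the energy. Its proof takes place in physical space and uses a gauge built from barycenters.
\end{abstract}

\maketitle

\section{Introduction and Overview}

\subsection{The main result and its history}

Let $(\calM,g)$ be a smooth, connected, complete Riemannian manifold, and give $\R^{2+1}$ the metric $-dt^2+dx^2$. A map $u:\R^{2+1}\to\calM$ is a {\em wave map} if
\[
D^\alpha\del_\alpha u=0,
\]
where $D$ is the pull-back of the Levi-Civita connection. Write $\del u=(\del_tu,\nabla u)$. The energy $\int_{\R^2}|\del u|^2\,dx$ is conserved, and it is invariant under dilations. Following Klainerman, one expects negative curvature to prevent the formation of singularities. We study the following form of this problem:

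\medskip
\noindent{\em What has to be known about a nonpositively curved target at infinity for all smooth data to have smooth global evolutions?}
\medskip

For small energy, global regularity is due to Tao~\cite{T1} for spheres, to Krieger~\cite{Kr} for the hyperbolic plane, and to Tataru~\cite{Tat} for targets with a uniform isometric embedding into Euclidean space. An embedding with a uniform tubular neighborhood requires both bounded curvature and polynomial volume growth, see Petrunin~\cite{Pet}.

At large energy, wave maps into $S^2$ can blow up~\cite{KST}, \cite{RS}. Sterbenz and Tataru~\cite{ST1}, \cite{ST2} proved that for compact targets, and hence for their covers, blowup requires a harmonic sphere. This had been shown by Struwe~\cite{Str} for equivariant maps. Lawrie and Oh~\cite{LO} refined the resulting energy threshold for surfaces, and Colbrook~\cite{Col} recently showed that a harmonic sphere does lead to blowup for all closed targets of dimension two or three. Tao~\cite{T3} treated hyperbolic spaces. The point of departure for this paper is the theorem of Krieger and Schlag~\cite[Theorem~1.1]{KS}. For hyperbolic Riemann surfaces it gives global regularity, scattering, and a bound on the Strichartz norms in terms of the energy.

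In all of these large data theorems the universal cover of the target has a compact quotient. It is therefore harmless if the solution travels far in the target. For a general target this is the central difficulty: the energy does not control the $L^\infty$ norm, and the solution might reach infinity in finite time through regions in which the geometry degenerates. Our main result excludes this under a condition on the sectional curvature alone.

\begin{theorem}\label{thm:main}
There are absolute constants $a>0$ and $C$ with the following property. Suppose that for some $o\in\calM$ and $K\ge1$ the sectional curvatures of $\calM$ satisfy
\begin{equation}\label{eq:curv}
-K\,(1+d(y,o))^{a}\le \sec_y\le 0\qquad\text{for all }y\in\calM.
\end{equation}
Then all smooth data $\R^2\to T\calM$ have a smooth global wave map evolution $u$.

Assume in addition that the data equal $(o,0)$ outside a disc of radius $r_0$, that their energy is at most $E$, and that $r_0|\del u(0,\cdot)|\le\Lambda$, where $E,\Lambda\ge2$. Then
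\begin{equation}\label{eq:main}
\sup_{\R^{2+1}}d(u,o)\le C\sqrt{E\log\Lambda}+C(KE)^C.
\end{equation}
Moreover, let $\vartheta$ be any smooth one-form on $\calM$ and put $\phi_\alpha=\vartheta(\del_\alpha u)$. Then
\begin{equation}\label{eq:strich}
(-\Delta)^{-\gamma/2}\phi_\alpha\in L^p_tL^q_x(\R^{2+1})
\end{equation}
whenever $\frac1p+\frac1{2q}\le\frac14$, $2\le q<\infty$, $\gamma=1-\frac1p-\frac2q$, and there are free waves $w^\pm$ of finite energy such that
\begin{equation}\label{eq:scat}
\max_{\alpha=0,1,2}\|\phi_\alpha(t)-\del_\alpha w^\pm(t)\|_{L^2}\to0\qquad\text{as }t\to\pm\infty.
\end{equation}
\end{theorem}

Up to the value of $K$, condition~\eqref{eq:curv} does not depend on $o$, and it passes to covers. It holds for every complete manifold with $-K\le\sec\le0$, in any dimension and however rapidly the curvature oscillates. It also holds for manifolds of unbounded curvature, such as $dr^2+f(r)^2d\theta^2$ with $f''=(1+r^2)^{a/2}f$, $f(0)=0$, $f'(0)=1$. For such targets we know of no earlier proof of global regularity without symmetry, even at small energy. The two scattering statements of~\cite{KS} correspond to taking for $\vartheta$ the differentials of the coordinates of an embedding, or a coframe on the universal cover. The bound~\eqref{eq:main} appears to be new for the hyperbolic plane as well. Its first term is needed already at $t=0$, as truncated logarithms show.

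The theorem falls short of a complete answer in two respects. The exponent $a$ produced by the proof is small, and we do not determine the optimal one. Also, for general $\calM$ we prove that the norms in~\eqref{eq:strich} are finite, but not that they are bounded by a function of the energy, as they are for the targets of~\cite{KS}.

\subsection{The a priori bound}

A solution whose image stays in a compact set is covered by the Sterbenz--Tataru theory. By scaling the metric of the target, matters therefore reduce to the following estimate.

\begin{prop}\label{prop:main}
Let $N$ be a Cartan--Hadamard manifold and $\calB\subset N$ a closed ball about $o$. Suppose that $\sec\ge-1$ within distance $2$ of $\calB$. Let $u:[0,T]\times\R^2\to\calB$ be a smooth wave map with data as in the second part of Theorem~\ref{thm:main}. Then
\[
d(u,o)\le C_0\sqrt{E\log\Lambda}+C_0E^{C_0}
\]
with an absolute constant $C_0\ge1$.
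\end{prop}

It is the polynomial dependence on $E$ which permits polynomial growth in~\eqref{eq:curv}. A compactness argument gives no such rate. The function space methods of~\cite{KS}, \cite{ST1} are not available either, since we cannot differentiate the curvature. We shall estimate the mean oscillation of $u$ directly, without ever propagating a norm stronger than the energy.

\subsection{An overview of the paper}

To locate $u$ at a point, we sum its mean oscillations over the dyadic scales of the backward light cone of that point. The energy flux only gives square summability. We show that the number of scales on which the oscillation exceeds $\lambda$ is $O(E^C\lambda^{-1/2})$, and this gives summability.

In Section~\ref{sec:gauge} we mollify $u$ by barycenters, following Karcher~\cite{Kar}, and transport vectors along the mollification parameter. This imitates Tao's caloric gauge~\cite{T2}, with barycenters in place of the heat flow. The connection is bounded by the mean oscillation times $\del u$, by means of a Carleson measure estimate. A related use of $\mathrm{BMO}$ is made in~\cite{FMS}.

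In Section~\ref{sec:transport} we show that a thin, coherently focusing wave cannot be created far from its focus. Integration along characteristics was used for radial wave maps by Christodoulou and Tahvildar-Zadeh~\cite{CT}, and parallel transport along a cone was used for Yang--Mills fields by Eardley and Moncrief~\cite{EM}. In Section~\ref{sec:improve} we combine this with the null structure. On those scales where almost all of the energy moves along the cone, the oscillation turns out to be smaller than any power of the remaining energy.

In Section~\ref{sec:rigid} we prove that most scales are of this kind. The argument is a quantitative version of the bubbling analysis of~\cite{Str}, \cite{ST2}. It rests on convexity and on the Morawetz estimate of Grillakis~\cite{Gr}, Tao~\cite{T2} and Sterbenz--Tataru~\cite{ST2}. Section~\ref{sec:conclusion} contains the proofs of Proposition~\ref{prop:main} and Theorem~\ref{thm:main}. The theorems of~\cite{ST1}, \cite{ST2} are invoked only after~\eqref{eq:main} has been established.

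\section{The barycentric gauge}\label{sec:gauge}

\subsection{Preliminaries}

Until Proposition~\ref{prop:main} is proved, $u$ is as in that proposition. We write $X\les Y$ for $X\le CY$, and
\[
X\lesE Y\quad\text{for}\quad X\le CE^CY,
\]
where $C$ is an absolute constant. We freely translate, dilate and reverse time. These operations preserve the bound $E$ on the energy, as well as the following property of the time slice which carries the data:
\begin{equation}\label{eq:data}
\int_{\Sigma}|\del u|\,dx\les\Lambda\rho\qquad\text{for every annulus $\Sigma$ of width $2\rho$.}
\end{equation}
Indeed, $\Sigma$ meets a disc of radius $r_0$ in a set of area $O(r_0\rho)$.

For a vector field $Y$ we write $Yu=du(Y)$. The stress-energy tensor
\[
\mathbf T(Y,Y')=\la Yu,Y'u\ra-\tfrac12\,Y^\alpha Y'_\alpha\,\la\del^\beta u,\del_\beta u\ra
\]
is divergence free, and nonnegative on pairs of future causal vectors. If $Y=\del_t+v\cdot\nabla$ and $|v|\le1$, then
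\begin{equation}\label{eq:TY}
2\mathbf T(Y,\del_t)=|Yu|^2+|\nabla u|^2-|v\cdot\nabla u|^2\ge(1-|v|)|\del u|^2.
\end{equation}
Given polar coordinates about some point of $\R^2$, let $L$ and $\uL$ be $\del_t$ plus and minus the radial derivative, and let $\del_\perp$ be the unit angular derivative. The energy flux through any cone satisfies
\begin{equation}\label{eq:flux}
\int dt\int_{|x|=t-c}\big(|Lu|^2+|\del_\perp u|^2\big)\le E.
\end{equation}

We use the following consequences of comparison geometry. The ball $\calB$ is convex, and the curvature tensor is $O(1)$ on it. For $P\in\calB$ one has, on $\calB$,
\begin{equation}\label{eq:hess}
g\le\Hess\tfrac12d(\cdot,P)^2\le(1+d(\cdot,P))\,g.
\end{equation}
The distance is convex on $N\times N$. Hence, for $0<\nu\le1$, the smooth function $d_\nu=(\nu^2+d^2)^{1/2}$ is convex, and by~\eqref{eq:hess} its Hessian on $\calB\times\calB$ is $O(\nu^{-1})$. If $u,u'$ are wave maps into $\calB$ and $\Box=-\del_t^2+\Delta$, the chain rule therefore gives
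\begin{equation}\label{eq:sub}
\Box\, d_\nu(u,u')\ge-C\nu^{-1}\big(|Xu|^2+|Xu'|^2\big)
\end{equation}
for every unit timelike vector $X$.

\subsection{Barycenters}

Let $\calA_rf(x)=\fint_{B(x,r)}f$. For $z=(t,x)$ put $Q(z,r)=[t-r,t+r]\times B(x,r)$. The mean oscillations of $u$ on discs and on cylinders are
\begin{align*}
\osc(t,x,r)&=\fint_{B(x,r)}\fint_{B(x,r)}d(u(t,y),u(t,y'))\,dy\,dy',\\
\osc Q(z,r)&=\sup_{t',t''\in[t-r,t+r]}\fint_{B(x,r)}\fint_{B(x,r)}d(u(t',y),u(t'',y'))\,dy\,dy'.
\end{align*}
Integration along segments gives the Poincar\'e inequalities
\begin{equation}\label{eq:poinc}
\osc(t,x,r)\les r\calA_r|\nabla u|(t,x),\qquad \osc Q(z,r)\les\sup_{|t'-t|\le r}\|\del u(t')\|_{L^2(B(x,r))}.
\end{equation}

Fix a smooth probability density $\eta$ supported in the unit disc. For $r\ge0$ let $u_r(t,x)\in\calB$ be the minimizer of
\[
P\mapsto\int d(P,u(t,x+ry))^2\,\eta(y)\,dy.
\]
By~\eqref{eq:hess} and the implicit function theorem, $u_r$ is smooth in $(r,t,x)$. It equals $u$ at $r=0$. The distance between two barycenters is at most the mean distance between the two maps which are being averaged, see~\cite[Theorem~6.3]{Stu}. Thus, for any constant vector $Y$,
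\begin{equation}\label{eq:bar1}
|Yu_r|\les\calA_r|Yu|.
\end{equation}
We also have
\begin{equation}\label{eq:bar2}
r|\del_ru_r(t,x)|\les\fint_{B(x,r)}d(u(t,y),u_r(t,x))\,dy\les\osc(t,x,r).
\end{equation}
The second inequality is again the contraction property. For the first, differentiate the equation $\int\exp_{u_r(t,x)}^{-1}(u(t,y))\,\eta((y-x)/r)\,dy=0$ with respect to $r$, and use the lower bound in~\eqref{eq:hess}.

Away from the center of polar coordinates, a small angular derivative forces a small oscillation.

\begin{lemma}\label{lem:rot}
Let $0<h\le1$, $0<r\le h|x|/10$, and $\Sigma=\{y:||y|-|x||\le r\}$. Then
\[
\osc(t,x,r)\les h^{1/2}\|\nabla u(t)\|_{L^2(\Sigma)}+h^{-1/2}\|\del_\perp u(t)\|_{L^2(\Sigma)}.
\]
\end{lemma}

\begin{proof}
The disc lies in a polar rectangle $I\times J$ of comparable area, where $|I|=2r$ and $|J|=3r/|x|$. Let $J'\supset J$ be an arc of length $|J|/h$. Join two points of $I\times J$ by moving along a circle to an angle $\theta\in J'$, then radially, and then along a circle again. Averaging over the two points and over $\theta$ gives
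\[
\osc(t,x,r)\les\frac1r\int_{I\times J'}\big(|\del_\perp u|+h|\nabla u|\big)\,dy.
\]
The area of $I\times J'$ is $O(r^2/h)$, and the claim follows by Cauchy--Schwarz.
\end{proof}

\subsection{The estimate for the connection}

Let $\rho>0$, and let $\bar e$ be a section of $u_\rho^*TN$. For $0\le r\le\rho$ let $e_r(t,x)$ be the parallel transport of $\bar e(t,x)$ along the curve $r\mapsto u_r(t,x)$. We call $e=e_0$ the {\em descent} of $\bar e$. It is a section of $u^*TN$.

\begin{lemma}\label{lem:gauge}
Fix a time $t$ and a set $\Sigma\subset\R^2$, and let $\Sigma^+$ be its $\rho$-neighborhood. Suppose that $|\bar e|\le1$ and that $\osc(t,x,r)\le b$ for $x\in\Sigma$ and $r\le\rho$. Let $Y$ be a vector field such that $|Y(t,y)-Y(t,x)|\le\lambda$ for $x\in\Sigma$ and $|y-x|\le\rho$. Then, for $0\le r\le\rho$,
\[
\|D_Ye_r\|_{L^2(\Sigma)}\le\|D_Y\bar e\|_{L^2(\Sigma)}+Cb\log\Big(2+\frac{\sqrt E}b\Big)\big\||Yu|+\lambda|\del u|\big\|_{L^2(\Sigma^+)}.
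\]
\end{lemma}

\begin{proof}
Let $G=1_{\Sigma^+}(|Yu|+\lambda|\del u|)$. Since $D_rD_Ye_r=R(\del_ru_r,Yu_r)e_r$, where $R$ is the curvature tensor, \eqref{eq:bar1} and~\eqref{eq:bar2} imply that on $\Sigma$
\[
|D_Ye_r|\le|D_Y\bar e|+C\int_0^\rho\osc(t,x,s)\,\calA_sG(x)\,\frac{ds}s.
\]
Pair the integral with a nonnegative $H\in L^2(\Sigma)$, and write $\int dx=\int dy\fint_{B(y,s)}dx$. By~\eqref{eq:poinc} the result is bounded by a constant times
\[
\iint\calA_{2s}G\,\calA_{2s}H\,d\pi,\qquad d\pi(y,s)=\min\big(b,\,s\calA_{2s}|\nabla u|(y)\big)\,\frac{dy\,ds}s.
\]
For any disc $B$ of radius $l$,
\[
\pi(B\times(0,l))\les\int_0^l\min\big(bl^2,\,sl\sqrt E\big)\frac{ds}s\les l^2\,b\log\Big(2+\frac{\sqrt E}b\Big).
\]
The lemma follows from Carleson's embedding theorem~\cite[Chapter~II]{Stein}.
\end{proof}

\section{Transport along the light cone}\label{sec:transport}

In this section time is reversed. The map $u$ is defined for $V\le t\le t_1$, the data are given at $t=t_1$, and $V\ge10^3\rho$. Polar coordinates are centered at $x=0$. Put
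\[
\Sigma_t=\{x:||x|-t|\le\rho\},\qquad \mathfrak g(t)=\rho^{-1/2}\Big\||Lu|+|\del_\perp u|+\frac\rho t|\del u|\Big\|_{L^2(\Sigma_t^+)}.
\]
Integrating~\eqref{eq:flux} over $|c|\le2\rho$ gives the first of the following two bounds. The second holds on every circle $|x|=\text{const}$ in $\Sigma_t$. It follows from~\eqref{eq:bar1}, since $L$ and $\del_\perp$ vary by $O(\rho/t)$ over distances $\rho$:
\begin{equation}\label{eq:g}
\int_V^{t_1}\mathfrak g(t)^2\,dt\les E,\qquad\int_{|x|=\text{const}}\big(|Lu_\rho|^2+|\del_\perp u_\rho|^2\big)\les\mathfrak g(t)^2.
\end{equation}

\begin{lemma}\label{lem:far}
Let $\bar e$ be a smooth section along $u_\rho(V,\cdot)$ over $\Sigma_V$, with descent $e$. Suppose that $|\bar e|\le1$, and that $\int_0^{2\pi}|D_\theta\bar e|\,d\theta\le A$ on each circle, where $A\ge1$. Then at time $V$
\[
\Big|\int_{\Sigma_V}\la e,\uL u\ra\frac{dx}{(\rho|x|)^{1/2}}\Big|\lesE A\Big(\frac\rho V\Big)^{1/6}+\Lambda\Big(\frac\rho{t_1}\Big)^{1/2}.
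\]
\end{lemma}

\begin{proof}
{\em Step 1: the section.} Extend $\bar e$ to a section $f$ along $u_\rho$ by solving $D_Lf=0$. Then $D_LD_\theta f=R(Lu_\rho,\del_\theta u_\rho)f$. By~\eqref{eq:g}, on every circle and at all times,
\begin{equation}\label{eq:BV}
\int_0^{2\pi}|D_\theta f|\,d\theta\lesE A.
\end{equation}
We smooth $f$ on the angular scale $h=h(t)=(\rho/t)^{1/2}$. Let $\eta_1$ be a smooth probability density supported in $[-1,1]$, and put
\[
\tilde f(\theta)=\int\eta_1(y)\,\Pi_{\theta+hy\to\theta}\,f(\theta+hy)\,dy,
\]
where $\Pi$ is parallel transport along the image of the circle under $u_\rho$. Thus $|\tilde f|\le1$. In a frame which is parallel in $\theta$ this is a convolution. Writing $J=[\theta-h,\theta+h]$, we obtain
\[
|\tilde f-f|+h|D_\theta\tilde f|\les\int_J|D_\theta f|\,d\theta',\qquad
|D_L\tilde f|\les\int_J\big(|Lu_\rho||\del_\theta u_\rho|+t^{-1}|D_\theta f|\big)\,d\theta'.
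\]
In the second bound, the first term is the curvature swept out by the arc of transport, and the second arises from $|h'|\le h/t$. Young's inequality, \eqref{eq:g} and~\eqref{eq:BV} now give
\begin{equation}\label{eq:ftilde}
\|\tilde f-f\|_{L^2_\theta}+h\|D_\theta\tilde f\|_{L^2_\theta}\lesE h^{1/2}A,\qquad\|D_L\tilde f\|_{L^2_\theta}\lesE h^{1/2}(\mathfrak g^2+A/t).
\end{equation}

Let $\tilde e$ be the descent of $\tilde f$. By Lemma~\ref{lem:rot}, the hypothesis of Lemma~\ref{lem:gauge} holds on $\Sigma_t$ with $b=Ch^{1/2}(\sqrt E+t^{1/2}\mathfrak g)$. Hence, with $\kappa=h^{1/3}(1+t^{1/2}\mathfrak g)\rho^{1/2}\mathfrak g$,
\begin{equation}\label{eq:etilde}
\begin{split}
\|D_L\tilde e\|_{L^2(\Sigma_t)}&\lesE(\rho t)^{1/2}h^{1/2}(\mathfrak g^2+A/t)+\kappa,\\
\|D_{\del_\perp}\tilde e\|_{L^2(\Sigma_t)}&\lesE h^{1/2}A+\kappa.
\end{split}
\end{equation}

{\em Step 2: the transport identity.} The wave map equation can be written as
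\[
D_L\big(|x|^{1/2}\uL u\big)=\tfrac12|x|^{-1/2}Lu+|x|^{-3/2}D_\theta\del_\theta u.
\]
Let $I(t)=\int_{\Sigma_t}\la\tilde e,\uL u\ra(\rho|x|)^{-1/2}dx$. We differentiate in the coordinates $(t,t-|x|,\theta)$ and integrate by parts in $\theta$. This yields
\[
|I'(t)|\les(\rho t)^{-1/2}\int_{\Sigma_t}\big(|D_L\tilde e||\del u|+t^{-1}|Lu|+|D_{\del_\perp}\tilde e||\del_\perp u|\big)\,dx.
\]
Insert~\eqref{eq:etilde}, together with $\|\del u\|_{L^2}\le\sqrt E$ and $\||Lu|+|\del_\perp u|\|_{L^2(\Sigma_t)}\le\rho^{1/2}\mathfrak g$. Since $t^{-1/2}\mathfrak g\le\mathfrak g^2+t^{-1}$, we find that
\[
|I'(t)|\lesE A\,h(t)^{1/3}\big(\mathfrak g(t)^2+t^{-1}\big).
\]
By~\eqref{eq:g} the integral of this over $[V,t_1]$ is $\lesE A(\rho/V)^{1/6}$. By~\eqref{eq:data}, $|I(t_1)|\les\Lambda(\rho/t_1)^{1/2}$. Finally, $|\tilde e-e|=|\tilde f-f|$ at time $V$. So by~\eqref{eq:ftilde}, replacing $\tilde e$ by $e$ in $I(V)$ produces an error $\lesE A\,h(V)^{1/2}$.
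\end{proof}

\section{Self-improvement of the oscillation}\label{sec:improve}

\subsection{The normalized cone}\label{subsec:cone}

Fix a point of $(0,T]\times\R^2$. We translate, reverse time and dilate so that this point is the origin and the data are given at $t=1$. Its domain of dependence becomes $\calK=\{|x|\le t\le1\}$. On $\calK$ put
\[
v=\frac xt,\qquad Z=\del_t+v\cdot\nabla,\qquad\mathfrak e=\mathbf T(Z,\del_t),\qquad\calZ(t)=\int_{|x|\le t}\mathfrak e\,dx.
\]
By~\eqref{eq:TY}, $\calZ$ is small when almost all of the energy in $\calK$ lies near $\del\calK$ and moves along the generators. With $\mathbf j_i=\mathbf T(Z,\del_i)$, the conservation of $\mathbf T$ gives
\begin{equation}\label{eq:divZ}
\del_t\mathfrak e-\dv\mathbf j=-t^{-1}\la\del_tu,Zu\ra.
\end{equation}
We call a cylinder $Q((t,x),r)$ {\em admissible} if $t-|x|\ge10r$ and $t\le\frac12$.

\begin{lemma}\label{lem:start}
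If $Q$ is admissible and $\calZ\le\mu\le1$ at all times in $Q$, then $\osc Q\lesE\mu^{1/4}$.
\end{lemma}

\begin{proof}
Let $Q=Q((t,x),r)$, $h=\mu^{1/2}$, and $|t'-t|\le r$. We claim that $\osc(t',x,4r)\lesE\mu^{1/4}$. If $40r\le h|x|$, this follows from Lemma~\ref{lem:rot}, because $|\del_\perp u|^2\le2\mathfrak e$. Otherwise $1-|v|\gtrsim h$ on $B(x,4r)$, and it follows from~\eqref{eq:TY} and~\eqref{eq:poinc}. To compare two times in $Q$, move $B(x,r)$ by the flow of $Z$. It remains in $B(x,3r)$, and the mean displacement of $u$ is $O(\mu^{1/2})$ because $|Zu|^2\le2\mathfrak e$.
\end{proof}

\subsection{The iteration step}

\begin{lemma}\label{lem:step}
Let $0<\sigma\le\mu$, with $\mu$ below a small absolute constant, and put $\ell=\log(1/\sigma)$. Let $Q=Q((t_Q,x_Q),r_Q)$ be admissible, with $\sigma^{-101}t_Q\le\Lambda^{-2}$. Put $J=[t_Q/2,\sigma^{-101}t_Q]$. Suppose that $\calZ\le\mu$ on $J$, and that $\osc Q'\le b$ for all admissible $Q'$ centered at a time in $J$, where $b\ge\sigma$. Then
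\[
\osc Q\lesE\ell^3\big(\sigma+\mu^{1/12}b+b^2\big).
\]
\end{lemma}

\begin{proof}
Since $\osc Q\le b$, we may assume that $b\ell$ is smaller than any given absolute constant. Put
\begin{gather*}
\rho=\sigma^{10}r_Q,\qquad V=\sigma^{-100}r_Q,\\
\Omega=\{-3r_Q\le t-t_Q\le3V,\ |x-x_Q|\le t-t_Q+5r_Q\}.
\end{gather*}
On $\Omega$ we have $t\in J$ and $t-|x|\ge5r_Q$.

\medskip
{\em Step 1: the gauge.} Let $P=u_\rho(t_Q,x_Q)$. We claim that
\begin{equation}\label{eq:chain}
d(u_\rho,P)\les b\ell\qquad\text{on }\Omega.
\end{equation}
Given $(t,x)\in\Omega$, pass first through the cylinders $Q((t,x),r)$, $\rho\le r\le r_Q/2$, and then through the cylinders $Q((t+10s,x),r_Q/2+s)$, $0\le s\le V$. All of them are admissible. The final cylinders belonging to two points of $\Omega$ are at distance $O(V)$, and the translates between them are admissible too. We thus obtain a chain of $O(\ell)$ admissible cylinders, centered at times in $J$, in which consecutive members share a disc of comparable radius. Now~\eqref{eq:chain} follows from~\eqref{eq:bar2}.

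Let $\xi\in T_PN$ be a unit vector. Extend it to a vector field $\Xi$ by parallel transport along the geodesics from $P$. At distance $d\le1$ from $P$, the Jacobi equation gives $|\nabla\Xi|\les d$, and it shows that the differential of $\exp_P$ differs from parallel transport by $O(d^2)$. Put
\[
\bar e=\Xi\circ u_\rho,\qquad\psi=\exp_P^{-1}u_\rho.
\]
Then on $\Omega$
\begin{equation}\label{eq:psi}
|D_Y\bar e|\les b\ell\,|Yu_\rho|,\qquad|\la\bar e,\del_\alpha u_\rho\ra-\la\xi,\del_\alpha\psi\ra|\les(b\ell)^2|\del u_\rho|.
\end{equation}
Let $e$ be the descent of $\bar e$. For $\Sigma\subset\Omega$ let $\Sigma^+$ be its $\rho$-neighborhood within each time slice. By Lemma~\ref{lem:gauge}, with $Y$ and $\lambda$ as there,
\begin{equation}\label{eq:De}
\|D_Ye_r\|_{L^2(\Sigma)}\lesE b\ell\,\big\||Yu|+\lambda|\del u|\big\|_{L^2(\Sigma^+)},\qquad 0\le r\le\rho.
\end{equation}
This holds on each time slice, and hence also in space-time.

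Put $\omega_\alpha=\la e,\del_\alpha u\ra$. Since $u$ is a wave map,
\begin{align*}
f&:=\del^\beta\omega_\beta=\la D^\beta e,\del_\beta u\ra,\\
F_{\beta\alpha}&:=\del_\beta\omega_\alpha-\del_\alpha\omega_\beta=\la D_\beta e,\del_\alpha u\ra-\la D_\alpha e,\del_\beta u\ra,
\end{align*}
and $\Box\omega_\alpha=\del_\alpha f+\del^\beta F_{\beta\alpha}$.

\medskip
{\em Step 2: the test function.} Let $\varphi$ be a smooth function supported in the unit ball of $\R^{2+1}$. Only finitely many fixed choices will be used. For $z_1=(t_1,x_1)\in Q$ and $\sigma r_Q\le U\le r_Q$ put $\varphi_U(z)=U^{-3}\varphi((z-z_1)/U)$. We shall prove that
\begin{equation}\label{eq:goal}
U\Big|\int\varphi_U\,\omega_\alpha\Big|\lesE\sigma+b\ell^2\mu^{1/12}.
\end{equation}
In Steps 2--4 the polar coordinates are centered at $x_1$, and we write
\[
s=t-t_1+3U,\qquad\tau=s-|x-x_1|.
\]
Let $W$ solve $\Box W=\varphi_U$ and vanish for $t\le t_1-U$. It is supported where $\tau\ge U$. By the standard decay estimates for free waves in the plane~\cite[Section~6.2]{Hor},
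\begin{equation}\label{eq:W}
|W|+|\Gamma W|+\tau|\del W|+\tau|\del\Gamma W|\les s^{-1/2}\tau^{-1/2},
\end{equation}
where $\Gamma$ is the scaling field, the rotation or a boost about $z_1$. In particular, $|LW|+|\del_\perp W|\les s^{-3/2}\tau^{-1/2}$ where $\tau\le s/10$.

Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The function $\tilde W=\chi(s/V)W$ is supported in $\Omega$, and it obeys the same bounds on $\del\tilde W$, $L\tilde W$ and $\del_\perp\tilde W$. Integration by parts gives
\begin{equation}\label{eq:rep}
\int\varphi_U\,\omega_\alpha=-\int\big(f\,\del_\alpha\tilde W+F_{\beta\alpha}\,\del^\beta\tilde W\big)+\int\big(2V^{-1}\chi'\,\del_tW+V^{-2}\chi''W\big)\,\omega_\alpha.
\end{equation}

\medskip
{\em Step 3: the null forms.} Divide the support of $\tilde W$ into blocks $\Sigma$ on which $S\le s\le2S$ and $H\le\tau\le2H$. Here $S,H\in\{U,2U,4U,\dots\}$ and $H\les S\les V$. On such a block the first integrand in~\eqref{eq:rep} is $O(S^{-1/2}H^{-3/2}\calN)$, where we may take
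\[
\calN=\begin{cases}|f|+|F|&\text{if }H>\mu^{1/2}S,\\ |f|+|F(L,\cdot)|+(H/S)|F|&\text{if }H\le\mu^{1/2}S.\end{cases}
\]
We claim that
\begin{equation}\label{eq:block}
\int_\Sigma\calN\lesE b\ell\,\mu^{1/12}(HS)^{1/2}.
\end{equation}
For the vector fields used below, \eqref{eq:De} applies with $\lambda\les\rho/S$. The terms containing $\lambda$ contribute $\lesE b\ell\rho\le b\ell\sigma^9(HS)^{1/2}$ to~\eqref{eq:block}, and we omit them.

Let $Y_0=Z$ and $Y_i=\del_i+v_i\del_t$ for $i=1,2$. Since $Y_iu=\del_iu-v_i\,v\cdot\nabla u+v_iZu$, formula~\eqref{eq:TY} shows that $|Y_iu|^2\les\mathfrak e$ for $i=0,1,2$. Substituting $\del_i=Y_i-v_i\del_t$ in $f$ and $F$ gives the usual null form inequality
\[
|f|+|F|\les\sum_{i=0}^2\big(|D_{Y_i}e||\del u|+|De||Y_iu|\big).
\]
Therefore $\int_\Sigma(|f|+|F|)\lesE b\ell\mu^{1/2}S$. This proves~\eqref{eq:block} if $H>\mu^{1/2}S$, and it takes care of the term $(H/S)|F|$ otherwise.

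Assume now that $H\le\mu^{1/2}S$. In the null frame,
\[
|f|+|F(L,\cdot)|\les|D_Le||\del u|+|De||Lu|+|D_{\del_\perp}e||\del_\perp u|.
\]
The set $\Sigma^+$ is covered by the cones $\tau=\text{const}\in[H/2,3H]$, and these lie in $\calK$. We use~\eqref{eq:flux} on each of them. We also integrate~\eqref{eq:divZ} over their interiors between $s=S$ and $s=2S$, noting that $t\ge s$. The result is
\begin{equation}\label{eq:twoflux}
\int_{\Sigma^+}\mathbf T(L,\del_t)\lesE H,\qquad\int_{\Sigma^+}\mathbf T(L,Z)\lesE\mu^{1/2}H.
\end{equation}
By the first bound and~\eqref{eq:De}, the angular term contributes $\lesE b\ell H\le b\ell\mu^{1/4}(HS)^{1/2}$.

For the two remaining terms, let $\Theta=|Z-L|$ be the Euclidean length of $Z-L$. Split $\Sigma$ into $\Sigma_1=\{\Theta\le\mu^{1/6}\}$ and its complement $\Sigma_2$. The function $\Theta$ varies by $O(\sigma^9)$ over distances $\rho$. By~\eqref{eq:De} it suffices to show that
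\[
\|Lu\|_{L^2(\Sigma_i^+)}^2\,\|\del u\|_{L^2(\Sigma_i^+)}^2\lesE\mu^{1/6}HS,\qquad i=1,2.
\]
The two factors are always $\lesE H$ and $\lesE S$ respectively, so we need to gain $\mu^{1/6}$ in one of them. The vector $Z-L+\Theta\del_t$ is future causal, whence
\[
|Lu|^2=\mathbf T(L,L)\le\mathbf T(L,Z)+\Theta\,\mathbf T(L,\del_t).
\]
By~\eqref{eq:twoflux}, the first factor is thus $\lesE\mu^{1/6}H$ on $\Sigma_1^+$. Next, $\frac12(L+Z)=\del_t+v'\cdot\nabla$ with $1-|v'|^2\ge\Theta^2/4$. So~\eqref{eq:TY} gives
\[
\Theta^2|\del u|^2\les\mathbf T(L,\del_t)+\mathfrak e.
\]
On $\Sigma_2^+$ the second factor is thus $\lesE\mu^{-1/3}(H+\mu S)\les\mu^{1/6}S$. This proves~\eqref{eq:block}.

There are $O(\ell)$ values of $S$, and $\sum_HU/H\les1$. Hence $U$ times the first integral on the right of~\eqref{eq:rep} is $\lesE b\ell^2\mu^{1/12}$.

\medskip
{\em Step 4: the incoming wave.} The last integral in~\eqref{eq:rep} is taken over $V\le s\le2V$. On these time slices $\|\omega\|_{L^2}\le\sqrt E$, and by~\eqref{eq:W}
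\[
\|W\|_{L^2}\les\ell^{1/2},\qquad U\|\del_tW\|_{L^2}\les1,\qquad U\|\del_tW\|_{L^2(\tau\ge r_Q/\sigma)}\les\sigma.
\]
After multiplication by $U$, the term with $\chi''$ and the region $\tau\ge r_Q/\sigma$ therefore contribute $\lesE\sigma$. Cover the rest by $O(\sigma^{-11})$ disjoint slabs $|\tau-\tau_0|\le\rho$. There we write
\[
\omega_\alpha=\tfrac12\,\del_\alpha\tau\,\la e,\uL u\ra+O(|Lu|+|\del_\perp u|).
\]
By~\eqref{eq:flux}, the error term contributes $\lesE(r_Q/(\sigma V))^{1/2}\le\sigma$.

For a fixed slab and a fixed time, the main term is the integral in Lemma~\ref{lem:far}, in the coordinates $(s-\tau_0,\,x-x_1)$, for the section $w\bar e$ with
\[
w=\tfrac12\,U(\rho|x-x_1|)^{1/2}\,\del_tW\,\del_\alpha\tau.
\]
By~\eqref{eq:W}, $|w|+|\del_\theta w|\les1$. By~\eqref{eq:psi} and~\eqref{eq:g} we may thus take $A\les1+V^{1/2}\mathfrak g$, and the average of this quantity over $V\le s\le2V$ is $\lesE1$. In the new coordinates the data are given at a time which is at least $\frac12$. The total contribution of the main terms is therefore
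\[
\lesE\sigma^{-11}\big((\rho/V)^{1/6}+\Lambda\rho^{1/2}\big)\le\sigma^{-11}(\sigma^{18}+\sigma^{55})\les\sigma.
\]
This completes the proof of~\eqref{eq:goal}.

\medskip
{\em Step 5: the return to $u$.} We have
\[
\del_r\la e_r,\del_\alpha u_r\ra=\del_\alpha\la e_r,\del_ru_r\ra-\la D_\alpha e_r,\del_ru_r\ra.
\]
On the time slices of $\Omega$, both $\del_ru_r$ and $De_r$ have $L^2$ norm $\lesE1$. We integrate this identity over $0\le r\le\rho$ and against $U\varphi_U$. It follows that replacing $\omega_\alpha$ by $\la\bar e,\del_\alpha u_\rho\ra$ in~\eqref{eq:goal} produces an error $\lesE\rho/U\le\sigma$. In view of~\eqref{eq:psi}, and since $\xi$ was arbitrary,
\begin{equation}\label{eq:dpsi}
U\Big|\int\varphi_U\,\del_\alpha\psi\Big|\lesE\delta:=\ell^2(\sigma+\mu^{1/12}b+b^2).
\end{equation}

Choose $\varphi$ with integral one, and let $\psi^U(z_1)=\int\varphi_U\psi$. Applying~\eqref{eq:dpsi} to $\varphi$ and to the functions $z^\alpha\varphi(z)$ gives
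\[
U|\del\psi^U|+U|\del_U\psi^U|\lesE\delta\qquad\text{on }Q,\quad\sigma r_Q\le U\le r_Q.
\]
Hence, for $U=\sigma r_Q$, the values of $\psi^U$ on $Q$ differ from each other by $\lesE\ell\delta$. On each time slice of $Q$, the energy bound shows that the means of $|\psi-\psi^U|$ and of $d(u,u_\rho)$ are $\lesE\sigma$. Finally, $\exp_P$ has Lipschitz constant $O(1)$ on the unit ball. We conclude that $\osc Q\lesE\ell\delta$.
\end{proof}

\begin{cor}\label{cor:floor}
For every $0<\eps<1$ there are $C_\eps$ and $\sigma_\eps>0$ with the following property. Suppose that $0<\sigma\le\sigma_\eps$, that $\sigma^{-C_\eps}t_*\le\Lambda^{-2}$, and that $\calZ\le\sigma^\eps$ on $[\sigma^{C_\eps}t_*,\sigma^{-C_\eps}t_*]$. Then
\[
\osc Q\le C_\eps E^{C_\eps}\sigma^{1/2}
\]
for all admissible $Q$ centered at time $t_*$.
\end{cor}

\begin{proof}
Let $\mu=\sigma^\eps$, $n=\lceil12/\eps\rceil$, and $C_\eps\ge101(n+1)$. For $0\le j\le n$ let $b_j$ be $\sigma$ plus the supremum of $\osc Q$ over the admissible cylinders centered at times in $[\sigma^{101j}t_*,\sigma^{-101j}t_*]$. By Lemma~\ref{lem:start}, $b_j\lesE\mu^{1/4}$. Lemma~\ref{lem:step} then gives $b_j\lesE\ell^3(\sigma+\mu^{1/12}b_{j+1})$. After $n$ steps we arrive at $b_0\le(CE^C\ell^3)^{n+1}\sigma$.
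\end{proof}

\section{The Morawetz estimate and rigidity}\label{sec:rigid}

We now show that $\calZ$ is small wherever the flux is small on sufficiently many scales. This is done under a bootstrap assumption, which will be verified in Section~\ref{sec:conclusion}.

\begin{defi}\label{def:P}
Let $0<m\le1$. In the original coordinates, let $\calO_m(T)$ be the supremum of the diameters of the sets
\[
u\big(Q((t,x),r/4)\cap([0,T]\times\R^2)\big),
\]
taken over all $0<t\le T$, $x\in\R^2$ and $0<r\le\Lambda^{-2}t$ for which $\int_{B(x,r)}|\del u(t)|^2\le m$.
\end{defi}

For the rest of this section we use the coordinates of Section~\ref{subsec:cone}. Let $\calF(t_1,t_2)$ be the flux~\eqref{eq:flux} through $\del\calK$ between the times $t_1$ and $t_2$. Implicit constants do not depend on $m$.

\begin{prop}\label{prop:rigid}
There are absolute constants $0<c_1<1$ and $C_1$ with the following property. Suppose that $\calO_m(T)\le1$, $t_*\le\Lambda^{-2}$, $n\ge C_1$, and $\calF(2^{-n}t_*,t_*)\le n^{-3}$. Suppose also that
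\begin{equation}\label{eq:alt}
\text{either}\quad n\ge(E/m)^{C_1}\qquad\text{or}\quad\int_{|x|\le t_*}|\del u(t_*)|^2\le m.
\end{equation}
Then $\calZ(t_*)\lesE n^{-c_1}$.
\end{prop}

\subsection{Almost self-similar maps are almost constant}

In the next lemma the cone has been dilated so that it contains the times $1\le t\le4$.

\begin{lemma}\label{lem:mean}
Let $k>0$ be below a small absolute constant, and let $k^{1/200}\le\delta\le\frac14$. Suppose that $\calF(1,4)\le k$, and that for some $t_0\in[2,3]$
\begin{equation}\label{eq:max}
\int_{[t_0-s,t_0+s]\cap[1,4]}\int_{|x|\le t}|Zu|^2\,dx\,dt\le sk\qquad\text{for all }s>0.
\end{equation}
If $|x_0|\le(1-\delta)t_0$, $r\le\delta/10$ and $Q=Q((t_0,x_0),r)$, then
\[
\fint_Q\fint_Qd(u(z),u(z'))\,dz\,dz'\lesE\delta^{-C}k^{1/400}.
\]
\end{lemma}

\begin{proof}
{\em Case 1: $r\ge k^{1/40}$.} By Poincar\'e's inequality on $\del\calK\cap\{1\le t\le4\}$, there is $P\in\calB$ whose mean distance from $u$ on this surface is $O(k^{1/2})$. Put
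\[
\nu=k^{1/10},\qquad F(t,v)=d_\nu(u(t,tv),P),\qquad w(v)=(1-|v|^2)^{-1/2}.
\]
In the coordinates $(t,v)$, with $S=t\del_t=tZ$,
\[
t^2\Box=\mathcal L+(2v\cdot\nabla_v+1-S)S,\qquad\mathcal L=w^{-1}\dv_v\big(w\,(I-v\otimes v)\nabla_v\big).
\]
Let $B$ be the disc $|v|\le\varrho:=(1-\nu^2)^{1/2}$. The function $\zeta=1-\nu w$ vanishes on $\del B$, and in $B$ it satisfies $0\le\zeta\le1$ and $|\nabla\zeta|\le\nu^{-2}$. Since $w(I-v\otimes v)\nabla w^{-1}=-v$,
\[
\int_B\zeta\,\mathcal LF\,dv=\int_Bv\cdot\nabla F\,dv=\varrho\int_{\del B}F-2\int_BF\,dv.
\]
We integrate this against $\chi(t)\,dt/t$, where $\chi\in C_c^\infty(1,4)$ is nonnegative and equals $1$ on $[\frac32,\frac72]$. By~\eqref{eq:sub} with $X=wZ$, we have $\Box F\ge-C\nu^{-3}|Zu|^2$ on $B$. After one integration by parts, the terms containing $S$ contribute $O(\nu^{-2}k^{1/2})$, since $|SF|\les|Zu|$. Radial integration from $\del B$ to $|v|=1$ shows that the boundary term contributes $O(\nu\sqrt E+k^{1/2})$. Altogether,
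\[
\int_{3/2}^{7/2}\int_BF\,dv\,dt\lesE\nu+\nu^{-2}k^{1/2}+\nu^{-3}k\les k^{1/10}.
\]
The cylinder $Q$ lies in this region. So the mean of $d(u,P)$ over $Q$ is $\lesE r^{-3}k^{1/10}\le k^{1/40}$.

\medskip
{\em Case 2: $r<k^{1/40}$.} We compare $u$ with its translates, as Korevaar and Schoen~\cite{KoS} do for harmonic maps. Pass to the Lorentz frame with origin $(t_0,x_0)$ and time direction $Z(t_0,x_0)$. The transformation and its inverse have norm $O(\delta^{-1/2})$. Thus $Q$ lies in a cylinder of radius $C\delta^{-1/2}r$ of the new frame, and we dilate this radius to $1$.

Put $R=k^{-1/200}$, and let $\mathcal C=\{|t|\le2,\ |x|\le R+2\}$ in the new coordinates. In the old coordinates, $\mathcal C$ lies within distance $s=C\delta^{-1}Rr$ of $(t_0,x_0)$. Here $s\le C\delta^{-1}R^{-4}\le\delta/10$, and $Z$ varies by $O(s)$ on $\mathcal C$. The energy bound and~\eqref{eq:max} therefore give, in the new coordinates,
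\[
\int_{\mathcal C}|\del u|^2\lesE\delta^{-C}R,\qquad\int_{\mathcal C}|\del_tu|^2\lesE\delta^{-C}R\,(k+s^2)\les\delta^{-C}R^{-7}.
\]
For $|y|\le2$ let $f(t,x)=d_{1/R}(u(t,x+y),u(t,x))$. Let $G$ be the radial solution of
\[
-\Delta G=\pi^{-1}1_{B(0,1)}-(\pi R^2)^{-1}1_{B(0,R)}
\]
which vanishes for $|x|\ge R$. Then $0\le G\les\log R$. Let $\chi\in C_c^\infty(-2,2)$ be nonnegative and equal to $1$ on $[-1,1]$. Testing~\eqref{eq:sub}, with $X=\del_t$, against $\chi(t)G(x)$ gives
\begin{align*}
\int\chi\,\Big(\fint_{B(0,1)}f-\fint_{B(0,R)}f\Big)\,dt&\le\iint\chi'G\,\del_tf+CR\log R\int_{\mathcal C}|\del_tu|^2\\
&\lesE\delta^{-C}R^{-5/2}\log R.
\end{align*}
On the other hand,
\[
\int\chi\fint_{B(0,R)}f\,dt\les R^{-1}+R^{-1}\|\nabla u\|_{L^2(\mathcal C)}\lesE\delta^{-C}R^{-1/2}.
\]
This controls spatial differences of $u$ on the unit cylinder, and temporal ones are controlled by $\del_tu$. The mean of $d(u(z),u(z'))$ over that cylinder is thus $\lesE\delta^{-C}R^{-1/2}$. Restriction to $Q$ costs another power of $\delta^{-1}$.
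\end{proof}

\subsection{Proof of Proposition~\ref{prop:rigid}}

We may assume that $E/n$ is below any given absolute constant, since otherwise the claim follows from $\calZ\les E$.

\medskip
{\em Step 1: the Morawetz estimate.} Let $\eps=n^{-2}$ and
\[
\beta=(1+\eps^2-|v|^2)^{-1/2},\qquad\calE(t)=\int_{|x|\le t}\beta\,\mathfrak e\,dx\gtrsim\calZ(t).
\]
One checks that $|v|^2\mathfrak e+v\cdot\mathbf j=|Zu|^2-(1-|v|^2)\la\del_tu,Zu\ra$. Together with~\eqref{eq:divZ} this gives
\[
\del_t(\beta\mathfrak e)-\dv(\beta\mathbf j)=-\frac{\beta^3}t\big(|Zu|^2+\eps^2\la\del_tu,Zu\ra\big)\le-\frac{|Zu|^2}{8t}+\frac{\eps|\del_tu|^2}t.
\]
On $\del\calK$ we have $\beta(\mathfrak e+v\cdot\mathbf j)=\eps^{-1}|Lu|^2$. Hence, for $2^{-n}t_*\le t_1\le t_2\le t_*$,
\begin{equation}\label{eq:mor}
\calE(t_2)+\frac18\int_{t_1}^{t_2}\!\!\int_{|x|\le t}|Zu|^2\,\frac{dx\,dt}t\le\calE(t_1)+\eps En+\frac{n^{-3}}\eps\le\calE(t_1)+\frac{2E}n.
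\end{equation}
Since $Z=|v|L+(1-|v|)\del_t$, we also have
\[
\beta\mathfrak e\les(1-|v|)^{-1/2}\big(|Lu|^2+|\del_\perp u|^2\big)+(1-|v|)^{1/2}|\del u|^2.
\]
Integrating~\eqref{eq:flux} over the cones $|x|=t-c$, we find that for $0<\delta\le\frac12$
\begin{equation}\label{eq:layer}
\frac1s\int_s^{2s}\int_{1-2\delta\le|v|\le1}\beta\mathfrak e\,dx\,dt\les\delta^{1/2}E.
\end{equation}

\medskip
{\em Step 2: the choice of a time.} By~\eqref{eq:layer} with $\delta=\frac12$, there is $t_1\in[2^{-n}t_*,2^{1-n}t_*]$ with $\calE(t_1)\les E$. By~\eqref{eq:mor}, there is then an interval $[s,4s]\subset[t_1,t_*]$ on which the space-time integral in~\eqref{eq:mor} is $O(E/n)$. Dilate so that $s=1$. Put $k=CE/n$ with $C$ large, and $\delta=k^{c_2}$ with a small absolute constant $c_2>0$. By the Hardy--Littlewood maximal inequality and~\eqref{eq:layer}, there is $t_0\in[2,3]$ at which~\eqref{eq:max} holds and
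\begin{equation}\label{eq:layer0}
\int_{1-2\delta\le|v|\le1}\beta\mathfrak e\,(t_0,x)\,dx\les\delta^{1/2}E.
\end{equation}
In Steps 3 and 4, the energy of a disc means its energy at time $t_0$.

\medskip
{\em Step 3: a Caccioppoli inequality.} Let $|x|\le(1-\delta)t_0$ and $r\le\delta/40$. Suppose that all discs $B(y,r/2)$ with $y\in B(x,4r)$ have energy at most $m$. We claim that
\begin{equation}\label{eq:cacc}
\int_{B(x,r)}|\del u(t_0)|^2\le m_*:=CE^Ck^{1/1000}.
\end{equation}
Since $t_*\le\Lambda^{-2}$, these discs satisfy the restriction on the radius in Definition~\ref{def:P}. As $\calO_m(T)\le1$, the image of
\[
Q'=[t_0-r/8,t_0+r/8]\times B(x,4r)
\]
has diameter $O(1)$. By Lemma~\ref{lem:mean}, this image contains a point $P$ for which $\fint_{Q'}d(u,P)^2\lesE\delta^{-C}k^{1/400}$. Let $f=\frac12d(u,P)^2$. We use~\eqref{eq:hess} in an orthonormal frame whose timelike vector is parallel to $Z$. On $Q'$ this yields
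\[
\Box f\ge C^{-1}\delta\,|\del u|^2-C\delta^{-1}|Zu|^2.
\]
Multiply by a cutoff which is supported in $Q'$ and equals $1$ on $Q''=[t_0-r/16,t_0+r/16]\times B(x,2r)$, and integrate by parts once. Since $|\del f|\le d(u,P)|\del u|$, we obtain from~\eqref{eq:max} that
\[
\frac1r\int_{Q''}|\del u|^2\lesE\delta^{-C}k^{1/800}.
\]
By the local energy inequality, the left-hand side controls the energy of $B(x,r)$. This proves~\eqref{eq:cacc} if $c_2$ is small enough.

\medskip
{\em Step 4: no concentration.} For $|x|\le(1-\delta)t_0$ put $h(x)=(1-\delta)t_0-|x|$. Let $\lambda$ be the largest number in $(0,\delta/200]$ such that all discs $B(x,\lambda h(x))$ have energy at most $m$. It exists because $u$ is smooth. If $r=\lambda h(x)$ and $y\in B(x,4r)$, then $\lambda h(y)\ge r/2$. By Step~3, all discs $B(x,\lambda h(x))$ therefore have energy at most $m_*$.

In the first case of~\eqref{eq:alt} we have $m_*<m$, provided $C_1$ is large. Maximality then forces $\lambda=\delta/200$. In the second case $\lambda=\delta/200$ holds automatically, since the energy in $\calK$ is nondecreasing in $t$. The disc $|v|\le1-2\delta$ is thus covered by $O(\delta^{-4})$ discs of energy at most $m_*$, and on it $\beta\le\delta^{-1/2}$. With~\eqref{eq:layer0} we get
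\[
\calE(t_0)\lesE\delta^{1/2}+\delta^{-5}k^{1/1000}\les k^{c_2/2}
\]
for small $c_2$. An application of~\eqref{eq:mor} between $t_0$ and $t_*$ finishes the proof, with $c_1=c_2/2$.\qed

\section{The proof of the main theorem}\label{sec:conclusion}

\subsection{Summation over the scales}

We keep the coordinates of Section~\ref{subsec:cone}.

\begin{lemma}\label{lem:sum}
Suppose that $\calO_m(T)\le1$ and $0<t_\sharp\le\Lambda^{-2}$. Then
\[
d\big(u(0,0),\,u_{t_\sharp/10}(t_\sharp,0)\big)\lesE m^{-C}.
\]
If $E_\sharp:=\int_{|x|\le t_\sharp}|\del u(t_\sharp)|^2\le m$, then this distance is $\lesE m^{1/4}$.
\end{lemma}

\begin{proof}
Let $I_j=[2^{-j-1}t_\sharp,2^{-j}t_\sharp]$. For $j\ge1$ put $b_j=\sup_{t\in I_j}\osc Q((t,0),t/10)$, so that $b_j\les E_\sharp^{1/2}$ by~\eqref{eq:poinc}. The curve $t\mapsto u_{t/10}(t,0)$ tends to $u(0,0)$ as $t\to0$. By~\eqref{eq:bar1} and~\eqref{eq:bar2}, its displacement over $I_0$ is $O(E_\sharp^{1/2})$, and its displacement over $I_j$ is $O(b_j)$ for $j\ge1$. It remains to bound $\sum b_j$.

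Assume first that $E_\sharp\le m$. Fix $\eps=c_1/32$ in Corollary~\ref{cor:floor}, and let $\sigma\le\sigma_\eps$. Choose an integer $n\lesE\sigma^{-1/32}$ so large that the conclusion of Proposition~\ref{prop:rigid} implies $\calZ\le\sigma^\eps$. Call $j\ge0$ {\em bad} if
\[
\calF(2^{-j-n-1}t_\sharp,\,2^{-j}t_\sharp)>n^{-3}.
\]
By~\eqref{eq:flux} there are at most $En^3(n+1)\lesE\sigma^{-1/8}$ bad indices. For all other indices, $\calZ\le\sigma^\eps$ on $I_j$. Corollary~\ref{cor:floor} shows that $b_j\le C_\eps E^{C_\eps}\sigma^{1/2}$, unless $j$ lies within $O(\log(1/\sigma))$ of zero or of a bad index. The number of exceptions is $\lesE\sigma^{-1/4}$.

Given $0<\lambda\les\sqrt E$, take $\sigma=\min\big(\sigma_\eps,(\lambda/(C_\eps E^{C_\eps}))^2\big)$. We obtain
\begin{equation}\label{eq:count}
\#\{j\ge1:b_j>\lambda\}\lesE\lambda^{-1/2}.
\end{equation}
Integration over $0<\lambda\les E_\sharp^{1/2}$ gives $\sum b_j\lesE E_\sharp^{1/4}\le m^{1/4}$.

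In the general case we require in addition that $n\ge(E/m)^{C_1}$. This multiplies the right-hand side of~\eqref{eq:count} by $m^{-4C_1}$, and the first assertion follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

We return to the original coordinates and first show that
\begin{equation}\label{eq:boot}
\calO_m(T)\le1\quad\Longrightarrow\quad\calO_m(T)\lesE m^{1/4}.
\end{equation}
Let $t,x,r$ be as in Definition~\ref{def:P}. Each time slice of the set $\{|x'-x|+|t'-t|\le r,\ t'\le T\}$ carries energy at most $m$. If $(t',x')\in Q((t,x),r/4)$ and $t'\le T$, then the backward cone of height $r/4$ from $(t',x')$ lies in this set, and $r/4\le\Lambda^{-2}t'$. By the second part of Lemma~\ref{lem:sum},
\[
d\big(u(t',x'),\,u_{r/40}(t'-r/4,x')\big)\lesE m^{1/4}.
\]
By~\eqref{eq:bar1}, the second point is within $O(m^{1/2})$ of $u_{r/40}(t,x)$. This proves~\eqref{eq:boot}.

Now fix $m=E^{-C}$, with $C$ so large that the conclusion of~\eqref{eq:boot} implies $\calO_m(T)\le\frac12$. The same implication holds for every $T'\le T$ in place of $T$. The function $T'\mapsto\calO_m(T')$ is nondecreasing, and it tends to $0$ with $T'$ because $u$ is Lipschitz on $[0,T]\times\R^2$. It is also continuous. Indeed, suppose that $B(x,r)$ qualifies in Definition~\ref{def:P} at a time in $(T',T'+h]$. Then either $r\le h$, or else $B(x,r-h)$ qualifies at time $T'$ by the local energy inequality. Hence $\calO_m(T'+h)\le\calO_m(T')+C(u)h$. We conclude that $\calO_m(T)\le\frac12$.

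Take any point of $(0,T]\times\R^2$ and normalize its cone. Let $t_\sharp=\Lambda^{-2}$. By Lemma~\ref{lem:sum}, $u(0,0)$ is within $CE^C$ of $u_{t_\sharp/10}(t_\sharp,0)$. By~\eqref{eq:bar2} and radial integration, the mean distance of the latter point from $u$ on the circle $|x|=t=t_\sharp$ is $O(\sqrt E)$. Following the generators of $\calK$ up to the data adds a mean distance of at most
\[
\int_{t_\sharp}^1\fint_{|x|=t}|Lu|\,dt\les\Big(\calF(t_\sharp,1)\int_{t_\sharp}^1\frac{dt}t\Big)^{1/2}\les\sqrt{E\log\Lambda}.
\]
It remains to estimate the data themselves, and for this we normalize $r_0=1$. For $x$ in the disc which supports them,
\[
d(u(0,x),o)\le\int_0^2\fint_{\del B(x,r)}|\nabla u(0,\cdot)|\,dr\les1+\sqrt{E\log(2\Lambda)},
\]
as one sees by splitting the integral at $r=1/\Lambda$. The proposition follows.\qed

\subsection{Global regularity}

The data lift to the universal cover $N$ of $\calM$. This is a Cartan--Hadamard manifold which again satisfies~\eqref{eq:curv}, and it suffices to prove Theorem~\ref{thm:main} for $N$. Smooth data in $N$ can be cut off outside any disc by means of $\exp_o$. By finite speed of propagation we may therefore assume that the data are as in the second part of the theorem. By time reversal it is enough to consider $t\ge0$.

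Let $[0,T_+)$ be the maximal interval of smooth existence. Take $T<T_+$, and let $R$ be the maximum of $d(u,o)$ over $[0,T]\times\R^2$. Put
\[
a=\frac1{2C_0},\qquad\kappa=K(3+R)^a\ge1.
\]
For the metric $\kappa g$, Proposition~\ref{prop:main} applies with $\kappa E$ and $\sqrt\kappa\,\Lambda$ in place of $E$ and $\Lambda$. It gives
\[
\sqrt\kappa\,R\le C_0\sqrt{\kappa E\log(\sqrt\kappa\,\Lambda)}+C_0(\kappa E)^{C_0}.
\]
Hence $R\les\sqrt{E\log\Lambda}+(KE)^{C_0}(3+R)^{1/2}$, and so
\[
R\les\sqrt{E\log\Lambda}+(KE)^{2C_0}.
\]
This is~\eqref{eq:main} on $[0,T_+)$. In particular, $u$ takes its values in a fixed closed ball $\calB\subset N$.

A neighborhood of $\calB$ is diffeomorphic to a Euclidean ball. By a partition of unity, we can thus find a closed Riemannian manifold $\calM'$ which contains an isometric copy of a neighborhood of $\calB$. Embed $\calM'$ isometrically in some $\R^n$ with $o$ at the origin, and write $\Phi$ for $u$ viewed as a map into $\R^n$. We use the following result, in which $S[I]$ is the solution space of~\cite{ST1} on the time interval $I$.

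\begin{theorem}[{\cite[Theorem~1.3]{ST1}, \cite[Theorems~1.3 and~1.5]{ST2}}]\label{thm:ST}
Let $\Phi$ be a smooth wave map into a closed manifold $\calM'\subset\R^n$, with data which are constant outside a compact set. Then either $\Phi$ extends smoothly to all $t\ge0$ and $\|\Phi\|_{S[0,\infty)}<\infty$, or a sequence of translates and dilates of its maximal forward development converges in $H^1_{\rm loc}((-1,1)\times\R^2)$ to a Lorentz transform of a nonconstant harmonic map $\R^2\to\calM'$ of finite energy.
\end{theorem}

The maximal time of existence of $\Phi$ in $\calM'$ is also $T_+$, since a continuation would remain near $\calB$ for a short time. Thus the harmonic map of the second alternative would take its values in $\calB$. Its squared distance from $o$ would be a bounded subharmonic function on $\R^2$, hence constant, and by strict convexity the map would be constant. Therefore $T_+=\infty$ and $\|\Phi\|_{S[0,\infty)}<\infty$.

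\subsection{Scattering}

We need the following facts about $S$ and the companion space for the nonlinearity, which we denote by $\mathbf N$. They are taken from Proposition~2.3, Theorem~4.1 and Section~5 of~\cite{ST1}. Here $P_j$ are the Littlewood--Paley projections, $\delta_0>0$ is a small absolute constant, and all bounds are uniform in the interval.

\begin{enumerate}
\item[(i)] The norm $\|\phi\|_S$ controls $\|\phi\|_{L^\infty}$ and the $\ell^2$ norm of the sequence $\|P_j\phi\|_S$. The latter controls $2^{-\gamma j}\|P_j\del\phi\|_{L^p_tL^q_x}$ for the exponents in~\eqref{eq:strich}.
\item[(ii)] If $\Box\phi=F$ with zero data, then $\|\del\phi\|_{L^\infty_tL^2_x}\les\|F\|_{\mathbf N}$. If $I$ is divided into intervals $I_i$, then $\sum_i\|F\|_{\mathbf N[I_i]}^2\les\|F\|_{\mathbf N[I]}^2$.
\item[(iii)] The expressions $\del^\alpha\phi_1\del_\alpha\phi_2$ and $\phi_3\,\del^\alpha\phi_1\del_\alpha\phi_2$ are bounded in $\mathbf N$ by the product of the norms $\sum_j\|P_j\phi_i\|_S$ of their factors.
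\item[(iv)] Composition with a function $G\in C_c^\infty(\R^n)$ preserves bounded subsets of $S$. On such sets it also preserves bounds of the form $\|P_j\phi\|_S=O(2^{-\delta_0|j|})$.
\item[(v)] Suppose that $\sup_j\|P_j\Phi\|_{L^\infty(I\times\R^2)}$ is small enough in terms of the energy and of $\calM'$. If $\|P_j\del\Phi\|_{L^2}=O(2^{-\delta_0|j|})$ at one time in $I$, then $\|P_j\Phi\|_{S[I]}=O(2^{-\delta_0|j|})$.
\end{enumerate}

From now on constants may depend on $u$ and $\vartheta$. Since the image of $u$ is relatively compact, $\phi_\alpha=G(\Phi)\cdot\del_\alpha\Phi$ for some $G\in C_c^\infty(\R^n;\R^n)$. By (i) and (iv), the sequence
\[
c_j=2^{-\gamma j}\big(\|P_j\del\Phi\|_{L^p_tL^q_x}+\|P_j\del G(\Phi)\|_{L^p_tL^q_x}\big)
\]
is square summable. In the low-high part of the product $G(\Phi)\cdot\del_\alpha\Phi$ we place $G(\Phi)$ in $L^\infty$. In the other two parts we place $\del\Phi$ in $L^\infty_tL^2_x$ and use Bernstein's inequality. This gives
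\[
2^{-\gamma j}\|P_j\phi_\alpha\|_{L^p_tL^q_x}\le C\sum_{i\ge j-C}2^{(1-\gamma)(j-i)}c_i.
\]
Since $\gamma<1$ and $p,q\ge2$, the Littlewood--Paley inequality yields~\eqref{eq:strich}.

By (i), each $P_j\Phi$ is Lipschitz and belongs to $L^6([0,\infty)\times\R^2)$. It therefore tends to zero uniformly as $t\to\infty$. Also $\|P_j\Phi\|_{L^\infty}\to0$ as $|j|\to\infty$. Hence (v) applies on $I=[T_1,\infty)$ for some $T_1$, because $\Phi(T_1)$ and $\del_t\Phi(T_1)$ are smooth and compactly supported. It follows that
\[
\|P_j\Phi\|_{S[I]}\le C2^{-\delta_0|j|},\qquad\text{and consequently}\qquad\|\Phi(t)\|_{L^\infty}\to0\quad\text{as }t\to\infty.
\]
The extrinsic equation has the form $\Box\Phi=A(\Phi)(\del^\alpha\Phi,\del_\alpha\Phi)$ with $A$ smooth and compactly supported. Write $A(\Phi)=A(0)+(A(\Phi)-A(0))$. Then (iii) and (iv) show that $\Box\Phi\in\mathbf N[I]$. By the second part of (ii), $\|\Box\Phi\|_{\mathbf N[t,t']}\to0$ as $t,t'\to\infty$. By the first part, the free waves which have the same data as $\Phi$ at time $t$ converge in the energy norm, as $t\to\infty$, to a free wave $\Phi^+$. Finally $G(\Phi(t))\to G(0)$ uniformly, so~\eqref{eq:scat} holds with $w^+=G(0)\cdot\Phi^+$. This completes the proof of Theorem~\ref{thm:main}.\qed

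\end{document}
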